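# Malle's conjecture for p-groups in characteristic p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a global function field of characteristic $p$ and $G$ any transitive $p$-group. We prove that $F$ has $X^{a+o(1)}$ $G$-extensions of discriminant at most $X$, where $a$ is the exponent predicted by Darda and Yasuda. We also prove an asymptotic formula, with the predicted power of the logarithm, under a purely local inequality. This inequality holds for all abelian $p$-groups and many wreath products, and resolution of singularities implies it for all $G$. For discriminants with bounded exponents, the asymptotic formula is unconditional for every $G$.

## 1. Introduction

Let $F$ be a global function field of characteristic $p$ with constant field $\mathbb F_q$. Let $G\subset S_d$ be a non-trivial transitive $p$-group. A *$G$-extension* is a continuous surjection $\rho:\mathrm{Gal}_F\to G$. It is *regular* if it remains surjective over $F\overline{\mathbb F}_q$. Let $|\rho|$ be the degree of the discriminant of the associated extension of degree $d$. Let $\mathcal N(X)$ count the $G$-extensions with $q^{|\rho|}\le X$, and let $\mathcal N_{\rm reg}(X)$ count the regular ones.

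For a power $Q$ of $q$, put $K_Q=\mathbb F_Q((t))$. A homomorphism $y:\mathrm{Gal}_{K_Q}\to G$ defines an étale algebra $L_y$ of degree $d$, with discriminant exponent $c(y)$. Put
$$n_r(Q)=|G|^{-1}\#\{y: c(y)=r\}.$$
Let $\kappa_r$ be the dimension of the locus $c=r$ in the moduli space of local $G$-torsors, and $b_r$ its number of top-dimensional irreducible components. Concretely (Lemma 2.1),
$$n_r(q^m)=\big(b_r(m)+O_r(q^{-m/2})\big)q^{m\kappa_r},$$
where $b_r(m)$ is periodic with mean $b_r>0$. If the locus is empty, put $\kappa_r=-\infty$. Define
$$a=\sup_{r\ge1}\frac{1+\kappa_r}{r},\qquad b=\sum_{1+\kappa_r=ar}b_r,\qquad \beta=\limsup_{r\to\infty}\frac{\kappa_r}{r}\le a .$$
The wild form of Malle's conjecture, due to Darda and Yasuda [DY1], predicts the order of magnitude $X^a(\log X)^{b-1}$ after a thin set is removed.

### Previous results

* Abelian $p$-extensions have been counted by conductor by Lagemann [La2] and He [He], and by last ramification break by Gundlach [Gu].
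* By discriminant, asymptotic formulas were known for $\mathbb Z/p$ (Lagemann [La1]) and for elementary abelian groups (Potthast [Po]).
* For general abelian $p$-groups, Darda and Yasuda [DY2] found the exponent $a$. They obtained the order of magnitude for "strongly suitable" heights, and left open whether the discriminant is one.
* For groups of class two over $\mathbb F_q(T)$, Gundlach and Seguin [GS1, GS2] proved an exact local–global principle for the last break, and deduced asymptotics for several families. They showed that the exact principle fails for the discriminant, and suggested that an averaged version should hold in general.

To my knowledge, the discriminant exponent had not been determined for non-abelian $p$-groups.

### New results

There is no restriction on $p$, $q$, the genus of $F$, or the nilpotency class.

**Theorem A.** For every $G$ and $\varepsilon>0$, as $X\to\infty$,
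$$X^{a-\varepsilon}\ll \mathcal N_{\rm reg}(X)\le\mathcal N(X)\ll X^{a+\varepsilon}.$$
If $0<b<\infty$, then also $\mathcal N_{\rm reg}(X)\gg X^a(\log X)^{b-1}$.

**Theorem B.**

1. Suppose $\beta<a$. Then $0<b<\infty$, and there is a periodic function $C$ of positive mean such that
$$\#\{\rho\text{ regular}:|\rho|=n\}=\big(C(n)+O(n^{-1+\varepsilon})\big)\,q^{an}n^{b-1}.$$
2. For every $G$ and every sufficiently large $B$, a formula of the same shape holds for the regular extensions all of whose discriminant exponents are at most $B$. Here $a$ and $b$ are computed using only $r\le B$.

The mean of $C$ is an explicit sum of Euler products; see Theorem 5.1, which also allows other heights.

**Theorem C.** The inequality $\beta<a$ holds in each of these cases:

1. $G$ is abelian.
2. $G=A\wr H$, where $A\ne1$ is an abelian $p$-group acting regularly and $H$ is any transitive $p$-group. This includes the Sylow $p$-subgroups of $S_{p^n}$.
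3. $G$ is arbitrary, and $\mathbb A^d/G$ has a log resolution of the discriminant locus which is an isomorphism outside that locus.

I do not prove $\beta<a$ unconditionally for every $G$. Theorems A and B(2) do not need it.

Theorem A also extends the theorem of Klüners and Malle [KM] on nilpotent Galois extensions of number fields to wild characteristic.

**Corollary D.** Let $G=P\times G'$ be nilpotent and act regularly, where $P\neq1$ is its Sylow $p$-subgroup and $G'\ne1$. Let $\ell$ be the least prime dividing $|G'|$. Then $\mathcal N(X)=X^{a+o(1)}$ with
$$a=\max\Big(\frac{a(P)}{|G'|},\ \frac{\ell}{(\ell-1)|G|}\Big).$$

### Method

There are two main steps.

Theorem 2.2 shows that dimensions control the local counts even over a fixed small residue field. It uses Serre's mass formula [Se] and Temkin's Kähler seminorm [Te], and needs no resolution of singularities.

Proposition 4.1 is an averaged local–global principle for all $p$-groups. We prove it by induction on the nilpotency class. The auxiliary group in the induction is borrowed from Green and Tao's work on nilmanifolds [GT]. Differencing over several primes in nilpotent extensions goes back to Smith [Sm].

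## 2. Local counting

Write $K=K_Q$ and $O=\mathbb F_Q[[t]]$. Let $U\subset\mathbb A^d$ be the locus of distinct coordinates, and put $Y=U/G$. A point $x$ has a polynomial
$$P_x=\prod_i(T-x_i)=T^d+u_1T^{d-1}+\dots+u_d$$
with discriminant $\Delta$. The map $u:Y\to\{\Delta\ne0\}$ is finite étale. Let $\mu$ be the measure on $Y(K)$ defined by $\omega=du_1\wedge\dots\wedge du_d$, normalized by $\operatorname{vol}(O)=1$.

View $L_y$ inside $(K^{\rm sep})^d$. Each point of $Y(K)$ has exactly $|G|$ preimages in $\bigsqcup_y (L_y\cap U)$. In a basis of the maximal order $O_y$, the Jacobian of $x\mapsto u$ is a Vandermonde determinant times a square root of the discriminant of $L_y$. Hence, with $\operatorname{vol}(O_y)=1$,
$$\mu(Z)=\frac1{|G|}\sum_y Q^{-c(y)/2}\int_{x\in L_y,\ x\mapsto Z}|\Delta(x)|^{1/2}\,dx. \tag{1}$$
For $x\in O_y$ we have $\operatorname{ord}\Delta(x)\ge c(y)$, with equality exactly when $O[x]=O_y$.

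We use the following form of Hensel's lemma. Every étale $\mathbb F_q[u]$-algebra has a presentation $\mathbb F_q[u,w]/(\Theta)$ in which $\partial\Theta/\partial w$ is a square invertible matrix. Newton's method gives a constant $C_0$, depending only on the presentation, with this property.

**(N)** Suppose $(u,w)$ has coordinates in $k((t))$ of order $\ge -M$, where $M\geq1$, and $\operatorname{ord}\Theta(u,w)\ge T>2C_0M$. Then there is a unique $w'$ with $\Theta(u,w')=0$ and $\operatorname{ord}(w'-w)>C_0M$. It satisfies $\operatorname{ord}(w'-w)\ge T-C_0M$.

For $N\trianglelefteq G$, let $n_{r,N}(Q)$ be the contribution to $n_r(Q)$ of those $y$ whose inertia group has normal closure $N$.

**Lemma 2.1.** If $n_r$ is not identically zero, there are an integer $\kappa_r$ and finite sets $W_{r,N}$ with Frobenius action, not all empty, such that
$$n_{r,N}(q^m)=\big(b_{r,N}(m)+O_r(q^{-m/2})\big)q^{m\kappa_r}.$$
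Here $b_{r,N}(m)$ is the number of fixed points of $\mathrm{Frob}^m$ on $W_{r,N}$.

*Proof.* For $k/\mathbb F_q$ algebraic, let $Z(k)$ consist of the $x\in Y(k((t)))$ such that $P_x$ is integral, $\operatorname{ord}\Delta(x)=r$, and $k[[t]][T]/(P_x)$ is regular. Regularity says that $P_x,\partial_tP_x,\partial_TP_x$ have no common zero modulo $t$.

Present $\mathbb F_q[Y]$ as in (N). The coordinates $w$ are integral over $\mathbb F_q[u,1/\Delta]$, so their orders are bounded below on $Z(k)$. Take $e$ large and $e'$ much larger. Let $J$ be the set of truncations $(u\bmod t^{e'},\,w\bmod t^e)$ of points of $Z(\overline{\mathbb F}_q)$.

By (N), $J$ is also the set of truncations of sufficiently good approximate solutions. So it is constructible, by Chevalley's theorem. Again by (N), a point of $J$ together with a lift of $u$ comes from exactly one point of $Z(\overline{\mathbb F}_q)$. Uniqueness gives Galois descent, so $\mu(Z(\mathbb F_Q))=Q^{-de'}\#J(\mathbb F_Q)$.

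The inertia group of $x$ lies in $N$ exactly when $x$ lifts to $(U/N)(\overline{\mathbb F}_q((t)))$. Make the same construction for $U/N$, with a larger $e$ and a common large $e'$. It shows that this condition depends only on the image of $x$ in $J$ and is constructible. Thus $J$ splits into constructible sets $J_N$ according to the normal closure of inertia.

The generators of $O_y$ have volume $1-O(1/Q)$. So (1) gives
$$Q^{-de'}\#J_N(\mathbb F_Q)=Q^{-r}n_{r,N}(Q)\,(1+O(1/Q)).$$
Apply the Lang–Weil estimate. Small $Q$ cause no difficulty, since $n_r(Q)$ is finite and $c$ is invariant under unramified base change. ∎

The error term in Lemma 2.1 depends on $r$, so the lemma says nothing about large $r$ for fixed $Q$. The next theorem supplies this.

**Theorem 2.2.** If $\beta'>\beta$, then $n_r(Q)\le Q^{\beta' r}$ for all sufficiently large $r$, uniformly in $Q$.

*Proof.* **Step 1: reduction to volumes.** For $x\in O_y\cap U$, put $R(x)=\operatorname{ord}\operatorname{Nm}((\partial_tP_x)(x))$. Let $\pi$ be a uniformizer in each factor of $L_y$. The different is generated by $dt/d\pi$. Differentiating $P_x(x)=0$ therefore gives
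$$R(x)=\operatorname{ord}\Delta(x)-c(y)+\operatorname{ord}\operatorname{Nm}(dx/d\pi)\ \ge\ \operatorname{ord}\Delta(x)-c(y). \tag{2}$$

There is $B=B(d)$ such that every $O_y$ contains an $x$ with $R(x)\le B$. To see this, take $\zeta_i+\pi_i+c_i$ in the $i$-th factor, where $\zeta_i$ generates its constant field and $c_i\in t^2O$. This element generates the ring of integers of the factor and has unit derivative. Choose the $c_i$ successively, each avoiding at most $d^2$ classes modulo a bounded power of $t$, so that roots from different factors have differences of bounded order. Then (2) bounds $R(x)$.

The condition $R(x)\le B$ depends only on $P_x\bmod t^{B+2}$. Put
$$Z_m(Q)=\{x\in Y(K_Q):P_x\text{ integral},\ \operatorname{ord}\Delta(x)=m,\ R(x)\le B\}.$$
By (1) and (2),
$$\mu(Z_m(Q))\le\sum_{m-B\le r\le m}Q^{-r}n_r(Q),\qquad Q^{-r-O(1)}n_r(Q)\le\sum_{r\le m\le r+B}\mu(Z_m(Q)). \tag{3}$$
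In particular $\beta\le1$ and $a<\infty$.

Suppose the theorem fails, and choose $\lambda$ with $\beta<1-\lambda<\beta'$. By (3), there are $m_i\to\infty$ and $Q_i$ such that $Z_i=Z_{m_i}(Q_i)$ has measure at least $Q_i^{-\lambda m_i}$. We will show that, for every $\varepsilon>0$ and infinitely many $i$,
$$\mu(Z_{m_i}(Q))\ge Q^{-(\lambda+O(\varepsilon))m_i}\quad\text{for all powers }Q\text{ of }Q_i. \tag{4}$$
Letting $Q\to\infty$ in (3) then gives $\beta\ge1-\lambda-O(\varepsilon)$, a contradiction.

**Step 2: a limiting valuation.** Let $\mathbb K=\mathbb F_q(Y)$. Call a sequence of subsets of the $Z_i$ *negligible* if their relative measures tend to zero.

For a nonzero $h\in\mathbb F_q[u]$, the set $\{u\in O^d:\operatorname{ord}h(u)\ge l\}$ has volume at most $CQ^{-l/C}$, where $C$ depends only on $h$. This follows by induction on $d$, factoring $h$ in the last variable. Every nonzero element of $\mathbb F_q[Y]$ divides such an $h$, and has order $\geq-O(m_i)$ on $Z_i$. Hence, for each $g\in\mathbb K^\times$, the condition $|\operatorname{ord}g(x)|>Mm_i$ is negligible for some $M=M(g)$.

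For a $p$-basis $f=(f_1,\dots,f_d)$ of $\mathbb K$, write
$$\omega=j_f\,\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_d}{f_d}.$$
Let $\eta>0$. By change of variables, the set where all $|\operatorname{ord}f_l|\le Mm_i$ and $\operatorname{ord}j_f\ge(\lambda+\eta)m_i$ has measure at most
$$\deg(f)\,(2Mm_i+1)^d\,Q_i^{-(\lambda+\eta)m_i}.$$
So it is negligible too.

The field $\mathbb K$ is countable, and we may take $\eta$ rational. We can therefore choose $x_i\in Z_i$ avoiding each of these negligible sequences for all large $i$. After passing to a subsequence,
$$\nu(g)=\lim_i\operatorname{ord}g(x_i)/m_i$$
exists for every $g\in\mathbb K^\times$. This is a real valuation, and $\nu(j_f)\le\lambda$ for every $p$-basis $f$.

**Step 3: convergence of Taylor series.** Choose $f$ with $\nu(j_f)$ within $\varepsilon$ of its supremum. Put $\theta_l=f_l\,\partial/\partial f_l$. If $\theta_lg\ne0$, replacing $f_l$ by $g$ multiplies $j_f$ by $g/\theta_lg$. Therefore
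$$\nu(\theta_lg)\ge\nu(g)-\varepsilon\qquad(g\in\mathbb K).$$
Write $g=\sum_{J\in[0,p)^d}g_J^pf^J$. The $J$-th term equals $\prod_l(1-(\theta_l-J_l)^{p-1})g$, so it has valuation at least $\nu(g)-d(p-1)\varepsilon$. By iteration, every term of the expansion $g=\sum_{J\in[0,p^e)^d}g_J^{p^e}f^J$ has valuation at least $\nu(g)-d(p^e-1)\varepsilon$.

Let $g\mapsto\sum_I\partial_I(g)s^I$ be the Taylor homomorphism $\mathbb K\to\mathbb K[[s_1,\dots,s_d]]$ with $f_l\mapsto f_l(1+s_l)$. For $I\neq0$, choose $e$ with $|I|<p^e\le p|I|$. Then $\partial_I$ is linear over $p^e$-th powers, and $\partial_If^J=\binom JIf^J$. Hence
$$\nu(\partial_Ig)\ge\nu(g)-dp\varepsilon|I|. \tag{5}$$

**Step 4: a polydisc inside $Z_{m_i}$.** Choose an affine open subset of $Y$ on which $f$ is étale. Present it as $\mathbb F_q[f,w]/(\Theta)$ as in (N), with $u_1,\dots,u_d,\Delta,j_f$ among the nonzero coordinates $w_l$. Put $w^{(E)}(s)=\sum_{|I|<E}\partial_I(w)s^I$.

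The polynomial $\Theta(f(1+s),w^{(E)}(s))$ has no terms of degree below $E$. By (5), its coefficient of $s^I$ has valuation at least $-C_1-dp\varepsilon|I|$, with $C_1$ independent of $E$.

Fix $E$ large and evaluate these finitely many coefficients at $x_i$. Let $Q$ be any power of $Q_i$, and let $s\in K_Q^d$ satisfy $\operatorname{ord}s_l\ge2dp\varepsilon m_i$. Uniformly in $Q$ and $s$, as $i\to\infty$,
$$\operatorname{ord}\Theta\ge(dp\varepsilon E-C_1-o(1))m_i,\qquad \operatorname{ord}\big(w_l^{(E)}(s)/w_l(x_i)-1\big)\ge(dp\varepsilon-o(1))m_i .$$
We can apply (N) with $M=O(m_i)$, where the constant is independent of $E$. For large $i$ it gives a point $x(s)\in Y(K_Q)$ with
$$f_l(x(s))=f_l(x_i)(1+s_l),\qquad \operatorname{ord}\big(w_l(x(s))/w_l(x_i)-1\big)\ge\varepsilon m_i.$$
Thus $x(s)\in Z_{m_i}(Q)$ and $\operatorname{ord}j_f(x(s))\le(\lambda+o(1))m_i$. Integrating in the coordinates $s$ gives (4). ∎

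## 3. Equations for global homomorphisms

Fix a copy of $\bar k=\overline{\mathbb F}_q$ in $F^{\rm sep}$ and in each $K_Q^{\rm sep}$. For each place $v$ of degree $m$, fix a $\bar k$-linear embedding $F^{\rm sep}\to K_{q^m}^{\rm sep}$ identifying $F_v$ with $K_{q^m}$. Let $\Gamma_v$ be the maximal pro-$p$ quotient of $\mathrm{Gal}_{K_{q^m}}$. This group depends only on $m$, but its map to the global Galois group depends on $v$.

Fix a finite non-empty set of places $S_1$ with $\operatorname{Pic}(O_{S_1})=0$. For finite $S\supset S_1$, let $\Gamma_S$ be the Galois group of the maximal pro-$p$ extension unramified outside $S$. Let $\Phi_S$ be the free pro-$p$ product of the $\Gamma_v$ for $v\in S$. All these groups are free pro-$p$, by Artin–Schreier theory.

**Lemma 3.1.** Put $s=|S|-1$. The map $\Phi_S\to\Gamma_S$ is surjective, and its kernel is normally generated by $s$ elements $w_1,\dots,w_s$. For every finite $\Gamma_S$-module $M$ of $p$-power order, evaluation at the $w_i$ gives an exact sequence
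$$0\to Z^1(\Gamma_S,M)\to\bigoplus_{v\in S}Z^1(\Gamma_v,M)=Z^1(\Phi_S,M)\to M^s\to0. \tag{6}$$

*Proof.* By class field theory, the map on Frattini quotients is the quotient of $\prod_{v\in S}F_v^\times/p$ by the image of $O_S^\times/p\cong\mathbb F_p^s$. The latter group injects, because a local $p$-th power has zero differential. This proves surjectivity.

Let $\mathcal R$ be the kernel. Since $\Gamma_S$ is free, the five-term sequence identifies $\mathcal R/\mathcal R^p[\mathcal R,\Phi_S]$ with $O_S^\times/p$. Lift a basis to obtain the $w_i$. They are independent in the Frattini quotient of $\Phi_S$, so the last map in (6) is onto for $M=\mathbb F_p$. The general case follows by dévissage, since $Z^1(\Phi_S,-)$ is exact. ∎

Fix the $w_i$ for each $S$. A family $y=(y_v)_{v\in S}$ of local homomorphisms is a homomorphism $\Phi_S\to G$. Call it *global* if it factors through $\Gamma_S$. This happens exactly when
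$$e(y):=(y(w_1),\dots,y(w_s))=1 .$$

Write $\operatorname{br}(y_v)$ for the largest upper ramification break, taken to be $0$ if $y_v$ is unramified.

Let $\mathcal A_Q$ be the group of automorphisms of $K_Q^{\rm sep}$ that fix $\bar k$ and preserve $K_Q$. It is an extension of $\operatorname{Aut}(\mathbb F_Q[[t]]/\mathbb F_Q)$ by the inertia group. It acts on the local Galois group, preserves the ramification filtration, and acts trivially on the unramified quotient. Its orbits on homomorphisms to $G$ are finite.

## 4. The averaged local–global principle

In this section $G$ is any finite $p$-group. Consider the following data.

* A normal subgroup $N$ of class at most $k$, where $k\ge1$, written as a product of normal subgroups $N_i$ of $G$. We call the $N_i$ *colours*.
* A finite set $S_0\supset S_1$ of *frozen* places. Each carries an $N$-conjugacy class $\mathcal O_v\subset\operatorname{Hom}(\Gamma_v,G)$.
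* A finite set $J$ of *moving* indices. Each $j$ carries a degree $m_j$, a colour, and an $(\mathcal A_{q^{m_j}}\times N)$-orbit $\mathcal O_j$ of local homomorphisms. These homomorphisms have breaks at most an integer $B$, and the normal closure of their inertia group is the colour of $j$.

Assume that every colour is used at least $k+1$ times.

A *placement* is a tuple $\mathbf v=(v_j)$ of places with $\deg v_j=m_j$. Suppose the $v_j$ are distinct and outside $S_0$, and put $S=S_0\cup\{v_j\}$. Choose the components of $y:\Phi_S\to G$ independently and uniformly from their orbits. Then $y\bmod N$ does not depend on these choices.

Call such a placement *compatible* if $y\bmod N$ is global and surjective. The resulting homomorphism $\bar\rho$ is unramified outside $S_0$. By Lemma 3.1 it is the same for all compatible placements.

For a compatible placement, $e(y)\in N^s$, and we put
$$\delta(\mathbf v)=\sum_{e_0\in N^s}\Big|\mathbb P(e(y)=e_0)-|N|^{-s}\Big|.$$
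For all other placements put $\delta(\mathbf v)=0$. Finally, put $m=\min m_j$ and $h=\sum_{v\in S}(1+\operatorname{br}y_v)\deg v$.

**Proposition 4.1.** There are $C,\gamma>0$, depending only on $F,|G|,k,B$, such that the average over all placements satisfies
$$\mathbb E_{\mathbf v}\,\delta(\mathbf v)\le C^s\,h\,q^{-\gamma m}.$$

In the proof we may assume that $q^m$ is large and that a compatible placement exists.

### 4.1. Two lemmas

Let $L/F$ be the extension cut out by $\bar\rho$, with group $\bar G=G/N$. Let $M$ be a finite $\mathbb F_p[\bar G]$-module. For $S\supset S_0$, let $\mathcal D(S)$ be the group of $\bar G$-equivariant $\mathbb F_p$-linear maps $\Omega$ from $M$ to the Cartier-fixed differentials of $L$ with no poles outside $S$.

Cartier-fixed differentials are logarithmic. So their poles are simple, with residues in $\mathbb F_p$. Since the Cartier operator is $p^{-1}$-linear, Cartier-fixed differentials that are independent over $\mathbb F_p$ remain independent over $\bar k$.

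Fix a non-trivial character $\psi$ of $\mathbb F_p$. By Artin–Schreier theory, $H^1(\Gamma_v,M)=\mathcal E_v/\wp\mathcal E_v$, where $\mathcal E_v=(M\otimes F_v^{\rm sep})^{\rm Gal}$.

**Lemma 4.2.** The formula $\lambda_v(\xi)=\psi(\operatorname{Tr}\operatorname{Res}_v\Omega(\xi))$ identifies $\mathcal D(S)$ with the families $(\lambda_v)_{v\in S}$ of characters of $H^1(\Gamma_v,M)$ whose product is trivial on $H^1(\Gamma_S,M)$. Moreover, $|\mathcal D(S)|\le|M|^{|S|-1}$.

*Proof.* The extension $O_{L,S}/O_S$ is étale. So $\mathcal E=(M\otimes O_{L,S})^{\bar G}$ is a vector bundle, with $\mathcal E\otimes F_v=\mathcal E_v$ and $H^1(\Gamma_S,M)=\mathcal E/\wp\mathcal E$.

By residue duality, the continuous characters of $\bigoplus_{v\in S}\mathcal E_v$ trivial on $\mathcal E$ are given by the elements
$$\Omega\in\mathcal E^\vee\otimes\Omega^1_{O_S}=\operatorname{Hom}_{\bar G}(M,\Omega^1_{O_{L,S}}).$$
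Frobenius and the Cartier operator are adjoint for this pairing. So the character kills the open subgroups $\wp\mathcal E_v$ exactly when $\Omega$ is Cartier-fixed. The bound follows from (6). ∎

For $\tau\in\mathbb F_Q^\times$, let $\alpha_\tau$ be the substitution $t\mapsto\tau t$.

**Lemma 4.3.** Let $A$ be a finite unramified $\mathrm{Gal}_{K_Q}$-module of $p$-power order. Let $\zeta\in H^1(K_Q,A)$ have breaks at most $B$ on inertia, and let $\lambda$ be a character of $H^1(K_Q,A)$. Then $\tau\mapsto\lambda(\alpha_\tau\zeta)$ is constant or has mean $O_B(Q^{-1/2})$.

*Proof.* The group $\mathbb F_Q^\times$ has order prime to $p$ and fixes the unramified classes. After dividing $\lambda$ by the invariant character $(\prod_\tau\lambda\circ\alpha_\tau)^{1/(Q-1)}$, we may assume that $\lambda$ kills these classes.

Let $k'((t))$ be an unramified extension splitting $A$. Local reciprocity embeds the classes with breaks at most $B$, modulo unramified classes, in $\operatorname{Hom}(V,A)$, where $V=(1+tk'[[t]])/(1+t^{B+1}k'[[t]])$. Extend $\lambda$ to that group. Our function then has the form $\prod_l\chi_l(u_l(\tau t))$, possibly after inverting $\tau$. Here $u_l\in V$ and the $\chi_l$ are characters of $V$.

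For $g=\prod_i(1-\tau_iz)\in1+z\mathbb F_Q[z]$, put
$$\Psi(g)=\prod_l\chi_l\Big(\prod_iu_l(\tau_it)\Big).$$
The coefficient of $t^n$ in the inner product is symmetric and homogeneous of degree $n$ in the $\tau_i$. It therefore depends only on $g\bmod z^{n+1}$. So $\Psi$ is a character of the principal units modulo $z^{B+1}$. If it is trivial, our function is constant. Otherwise Weil's theorem gives $|\sum_{\tau\in\mathbb F_Q}\Psi(1-\tau z)|\le B\sqrt Q$. ∎

### 4.2. Proof of Proposition 4.1 for abelian $N$

Write $N$ additively, and fix $\eta_j\in\mathcal O_j$ for each $j$.

**Step 1: most placements are non-degenerate.** Fix a colour $N_i$, put $M=N_i/pN_i$, and choose two indices $j,j'$ of this colour. The restriction of $\eta_j$ to inertia, projected to $M$, has an Artin–Schreier normal form
$$\sum_{1\le l\le B,\ p\nmid l}\xi_{j,l}\,t^{-l},\qquad\xi_{j,l}\in M\otimes\bar k .$$
The conjugates of the inertia group generate $M$. So a nonzero $\Omega\in\mathcal D(S)$ is nonzero on the inertia group. By the independence noted above, some $\Omega(\xi_{j,l})$ is then a nonzero differential of $L\bar k$.

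Our fixed embedding at $v$ determines a point $P_v$ on the curve of $L\bar k$. Say that $\Omega$ is *degenerate at $(j,v)$* if every $\Omega(\xi_{j,l})$ vanishes at $P_v$.

By Riemann–Hurwitz, each nonzero differential in question has $O(h)$ zeros. There are at least $q^{m/2}$ places of degree $m_j$. Consequently, if $S'\supset S_0$ is a fixed set with at most $s+1$ elements and total degree $O(h)$, Lemma 4.2 gives
$$\mathbb P_v\big(\text{some nonzero }\Omega\in\mathcal D(S')\text{ is degenerate at }(j,v)\big)\le\epsilon_0:=C^shq^{-m/2}. \tag{7}$$
The same holds for $j'$.

We claim that, outside a proportion $O(\epsilon_0^{1/2})$ of placements, no nonzero $\Omega\in\mathcal D(S)$ is degenerate at both $(j,v_j)$ and $(j',v_{j'})$.

Fix the set $S''$ of all the other places, and write $v=v_j$ and $v'=v_{j'}$. Those $\Omega$ with no pole above $v$ are covered by (7), with $S'=S''\cup\{v'\}$.

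For the rest, let $\mathcal B(v')$ be the set of $v\notin S''\cup\{v'\}$ for which some $\Omega_v\in\mathcal D(S''\cup\{v,v'\})$ has a pole above $v$ and is degenerate at $(j',v')$. Let $\pi(v')$ be the density of $\mathcal B(v')$. The residue of $\Omega_v$ at $P_{v'}$ lies in $\operatorname{Hom}(M,\mathbb F_p)$, so it takes at most $|M|$ values.

Suppose $v\ne\tilde v$ give the same residue. By equivariance, $\Omega_v-\Omega_{\tilde v}$ has no pole above $v'$. It is therefore a nonzero element of $\mathcal D(S''\cup\{v,\tilde v\})$, and it is degenerate at $(j',v')$. Cauchy–Schwarz and (7), applied to $v'$ with $v,\tilde v$ fixed, give
$$|M|^{-1}\,\mathbb E_{v'}\,\pi(v')^2\le\epsilon_0+q^{-m/2}.$$
This proves the claim. Discard the exceptional placements for every colour.

**Step 2: Fourier coefficients.** Fix a remaining compatible placement and a non-trivial character $\lambda$ of $N^s$. It suffices to prove $\mathbb E\,\lambda(e(y))\ll q^{-m/2}$.

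Choose a base family $y^0$ as follows. At a frozen place, take any member of $\mathcal O_v$. At $v_j$, take the unramified homomorphism agreeing with $\eta_j$ on a chosen Frobenius lift. Then $y=z\,y^0$ with $z=(z_v)\in Z^1(\Phi_S,N)$. By (6), $\lambda$ defines characters $\lambda_v$ of $Z^1(\Gamma_v,N)$, and
$$|\mathbb E\,\lambda(e(y))|=\prod_{v\in S}|\mathbb E\,\lambda_v(z_v)|.$$
Conjugation by $N$ adds a uniformly distributed coboundary to $z_v$. So the product vanishes unless every $\lambda_v$ factors through $H^1$, which we now assume.

Choose a colour $N_i$ such that $\lambda$ is non-trivial on $N_i^s$. Let $\lambda'$ be a power of $\lambda$ whose restriction to $N_i^s$ has order $p$. It is a non-trivial character of $M^s$, where $M=N_i/pN_i$. By (6) and Lemma 4.2, it corresponds to a nonzero $\Omega\in\mathcal D(S)$. By Step 1, there is an index $j$ of this colour such that $\Omega$ is not degenerate at $(j,v_j)$.

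Put $v=v_j$ and $Q=q^{m_j}$. The factor at $v$ is $\mathbb E_\alpha\lambda_v(\alpha\zeta)$. Here $\zeta\in H^1(\Gamma_v,N_i)$ is the class of $\eta_j\,(y^0_v)^{-1}$, and $\alpha:t\mapsto a_1t+a_2t^2+\cdots$ is a Haar-random automorphism. We may replace $\alpha$ by $\alpha\alpha_\tau$ and average over $\tau$ as well. By Lemma 4.2,
$$\lambda'_v(\alpha\alpha_\tau\zeta)=\text{const}\cdot\psi\Big(\operatorname{Tr}\sum_l c_l(\alpha)\tau^{-l}\Big),\qquad c_l(\alpha)=\operatorname{Res}\big(\alpha(t)^{-l}\,\Omega(\xi_{j,l})\big).$$

Choose $l$ such that $\Omega(\xi_{j,l})$ has order $-1$ or $0$ at $P_v$. Recall that $p\nmid l$.

* If the order is $-1$, then $c_l$ is affine-linear in $a_{l+1}$ with nonzero slope.
* If the order is $0$ and $l>1$, the same holds for $a_l$.
* If the order is $0$ and $l=1$, then $c_l$ never vanishes.

So $c_l(\alpha)\ne0$ with probability at least $1-1/Q$. For such $\alpha$, Weil's bound shows that the displayed function of $\tau$ is non-constant. It is a power of $\tau\mapsto\lambda_v(\alpha\alpha_\tau\zeta)$, which is therefore non-constant too. Lemma 4.3 shows that the factor at $v$ is $O(Q^{-1/2})$. ∎

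### 4.3. The inductive step

Let $k\ge2$. Write $\gamma_i$ for the lower central series of $N$. Put $N'=\gamma_2$ and $Z=\gamma_k$. By induction, the proposition holds for $(G/Z,N/Z)$.

By Fourier analysis on the cosets of $Z^s$, it remains to bound $\mathbb E f(e(y))$ for at most $|N|^s$ functions $f$ on $N^s$. Each $f$ is supported on one coset $e_0Z^s$ and satisfies $f(e_0z)=\lambda(z)$ for a non-trivial character $\lambda$ of $Z^s$.

**Duplication.** Let $J_1$ consist of one index of each colour. Define a second random family $y'$ as follows. For $j\in J_1$, choose $y'_{v_j}\in\mathcal O_j$ independently. At every other place, conjugate $y_v$ by an independent uniform element of $N'$.

Conditionally on the $N'$-conjugacy classes at those other places, $y$ and $y'$ are independent and identically distributed. Hence
$$|\mathbb E f(e(y))|^2\le\mathbb E\,f(e(y))\overline{f(e(y'))}. \tag{8}$$

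Let $\operatorname{diag}$ denote the diagonal embedding, and put
$$G^\square=\{(g,g'):g\equiv g'\bmod N\}/\operatorname{diag}Z,$$
$$N^\square=\{(n,n')\in N^2:n\equiv n'\bmod N'\}/\operatorname{diag}Z.$$
These are groups because $Z$ is central in $N$, and $N^\square\trianglelefteq G^\square$.

The commutator induces maps $N/\gamma_2\times\gamma_i/\gamma_{i+1}\to\gamma_{i+1}/\gamma_{i+2}$. So the $i$-th term of the lower central series of $N^\square$ is represented by pairs in $\gamma_i^2$ that are congruent modulo $\gamma_{i+1}$. For $i=k$ these pairs form $\operatorname{diag}Z$. Thus **$N^\square$ has class at most $k-1$.**

The normal closure of $\operatorname{diag}N$ in $G^\square$ contains $[\operatorname{diag}N,N\times1]=N'\times1$, so it equals $N^\square$. Hence the normal closures of the $\operatorname{diag}N_i$ are colours for $N^\square$.

The pair $(y,y')$ defines $y^\square:\Phi_S\to G^\square$. For $j\in J_1$, condition on $v_j$ and on the $N^\square$-conjugacy class of $y^\square_{v_j}$, and declare these places frozen. The remaining randomness is exactly that of Proposition 4.1 for $(G^\square,N^\square)$. Each new colour is used at least $k$ times, and $h$ has not increased.

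**Surjectivity.** Let $\theta:N\to\mathbb F_p$ be a nonzero $G$-invariant homomorphism. For some $j\in J_1$, the character $\theta\circ y_{v_j}$ of inertia is nonzero, with break $l\le B$. A substitution $t\mapsto\tau t+\cdots$ multiplies its leading Artin–Schreier coefficient by $\tau^{-l}$. So $\theta\circ y_{v_j}$ and $\theta\circ y'_{v_j}$ agree on inertia with probability $O(q^{-m})$. Discard these events for all $\theta$. They depend only on the data on which we conditioned.

The group $G^\square/N^\square$ is an extension of $G/N$ by $N/N'$. Suppose $\mathbf v$ is compatible for $(G,N)$. Then the image of $y^\square$ surjects onto $G/N$. It meets $N/N'$ in a $G$-submodule killed by no $\theta$. Since $G$ is a $p$-group, that submodule is all of $N/N'$. So $y^\square\bmod N^\square$ is surjective.

**Conclusion.** The function $f\otimes\bar f$ descends modulo $(\operatorname{diag}Z)^s$. It is supported in $(N^\square)^s$, because $Z\subset N'$. Its mean on $(N^\square)^s$ is zero, because the subgroup $(Z\times1)^s$ acts on it by $\lambda$.

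If $y^\square\bmod N^\square$ is not global, then $e(y^\square)\notin(N^\square)^s$ and the integrand in (8) vanishes. Otherwise the placement is compatible for $(G^\square,N^\square)$, and the conditional expectation is bounded by the corresponding $\delta$. By induction,
$$\mathbb E_{\mathbf v}\big[1_{\rm compatible}\,|\mathbb Ef(e(y))|^2\big]\ll q^{-m}+C^shq^{-\gamma m}.$$
Take square roots and sum over $f$. This proves Proposition 4.1, with new $C$ and $\gamma$. ∎

## 5. The global count

We now allow a general function $c$ on local homomorphisms, with values in $\mathbb Z_{\ge0}\cup\{\infty\}$. Define $n_r$, $a$, $b$ and $|\rho|=\sum_vc(\rho_v)\deg v$ from it as before. Assume:

* **(H1)** $c$ is invariant under conjugation and under $\mathcal A_Q$, vanishes exactly on unramified homomorphisms, and satisfies $\operatorname{br}(y)\ll c(y)$.
* **(H2)** The conclusion of Lemma 2.1 holds, and $0<a<\infty$.
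* **(H3)** For some $\beta'<a$, we have $n_r(Q)\le Q^{\beta'r}$ for all large $r$ and all $Q$.

By (H3), the supremum defining $a$ is attained, and only finitely often. So $0<b<\infty$.

The *class* of a ramified $y$ is the pair $(r,H)$, where $r=c(y)$ and $H$ is the normal closure of its inertia group. Call the class, and $y$, *dominant* if $1+\kappa_r=ar$ and $W_{r,H}\ne\emptyset$. The groups $H$ that occur in dominant classes will be our colours. Let $N$ be their product.

For a regular $G/N$-extension $\bar\rho$, put
$$E_{\bar\rho}(z)=\prod_v\frac1{|N|}\sum_{y\text{ lifting }\bar\rho_v}(z/q^a)^{c(y)\deg v}.$$
Terms with $c(y)=\infty$ are omitted.

**Theorem 5.1.** Under (H1)–(H3), the number of regular $G$-extensions with $|\rho|=n$ is
$$\big(C(n)+O(n^{-1+\varepsilon})\big)q^{an}n^{b-1},$$
where $C$ is periodic with mean
$$\frac{|N|}{(b-1)!}\sum_{\bar\rho\text{ regular}}\ \lim_{z\to1^-}(1-z)^bE_{\bar\rho}(z).$$
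The sum converges. It is positive if some regular $G$-extension has $|\rho|<\infty$.

*Proof.* **Step 0: local estimates.** Use (H3) for large $r$ and (H2) for the finitely many other $r$. This gives $\varrho>1$ with
$$\sum_v\ \sum_{y\text{ ramified, not dominant}}(\varrho/q^a)^{c(y)\deg v}<\infty. \tag{9}$$
For a dominant class $(r,H)$, (H2) gives
$$\sum_{\deg v=m}\#\{y\text{ of class }(r,H)\}\,q^{-arm}\ll1/m. \tag{10}$$

Now let $N_0\supset H$ be normal, and let $\bar\rho$ be a regular $G/N_0$-extension. Put $h(\bar\rho)=1+\sum_{v\text{ ramified}}(1+\operatorname{br}\bar\rho_v)\deg v$. Then
$$\sum_{\deg v=m}\frac{\#\{y\text{ of class }(r,H)\text{ lifting }\bar\rho_v\}}{|N_0|\,q^{arm}}=\frac{b_{r,H}(m)}m+O\big(h(\bar\rho)\,q^{-m/2}\big). \tag{11}$$
Indeed, such lifts exist only where $\bar\rho$ is unramified. Their number is then a class function of $\bar\rho(\mathrm{Frob}_v)$ with mean $|N_0|\,n_{r,H}(q^m)$. The extension is regular and has genus $O(h(\bar\rho))$. So the effective Chebotarev theorem [FJ, Prop. 6.4.8] equidistributes the Frobenius classes in degree $m$, with error $O(h(\bar\rho)q^{m/2})$.

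A *configuration* is a family $\mathbf y=(y_v)_{v\in S}$, where $S\supset S_1$ is finite and $y_v$ is ramified for $v\notin S_1$. Its size is $|\mathbf y|=\sum c(y_v)\deg v$. By Lemma 3.1, homomorphisms $\mathrm{Gal}_F\to G$ correspond bijectively to global configurations. For every fixed $C$, evaluating the generating series at $z=1-1/n$ and using (9) and (10) gives
$$\sum_{|\mathbf y|=n}C^{|S|}\ll q^{an}n^{O(1)}. \tag{12}$$

**Step 1: applying the local–global principle.** Fix a large $n$, and let $k$ be the nilpotency class of $G$. A place of a configuration is *large* if it lies outside $S_1$, has degree at least $(\log n)^2$, and carries a dominant $y_v$. A colour is *abundant* if it occurs at $k+1$ or more large places.

For a set $\mathcal C$ of colours, let $N_{\mathcal C}$ be their product. For a normal subgroup $N_0\supset N_{\mathcal C}$, define
$$T(\mathcal C,N_0)=\sum_{\mathbf y}|N_0|^{1-|S|}.$$
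The sum runs over configurations of size $n$ whose set of abundant colours is $\mathcal C$, and for which $\mathbf y\bmod N_0$ is a regular $G/N_0$-extension.

We claim that the number of regular $G$-extensions of size $n$ with abundant set $\mathcal C$ is
$$T(\mathcal C,N_{\mathcal C})+O(q^{an}/n). \tag{13}$$
This is trivial for $\mathcal C=\emptyset$, so assume $\mathcal C\neq\emptyset$.

A global configuration with abundant set $\mathcal C$ is regular if and only if it is regular modulo $N_{\mathcal C}$. Indeed, its geometric image contains inertia groups that normally generate $N_{\mathcal C}$, and a subgroup of $G$ surjecting onto $G^{\rm ab}$ equals $G$.

In each configuration, mark an ordered list of $k+1$ large places of every abundant colour. Weight each marking by the reciprocal of the number of markings. Group the marked configurations into families by fixing:

* the unmarked places and their $N_{\mathcal C}$-conjugacy classes;
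* the degrees and the $(\mathcal A_Q\times N_{\mathcal C})$-orbits at the marked places.

The weight is constant on each family. Each family is an instance of Section 4, with $h\ll n$ and $m\ge(\log n)^2$. At least half of all placements consist of distinct places outside the frozen set. Regularity modulo $N_{\mathcal C}$ holds for all compatible placements or for none.

By Proposition 4.1, we may replace the indicator of $e(\mathbf y)=1$ by $|N_{\mathcal C}|^{1-|S|}$. By (12), the total error is $O(q^{an}n^{O(1)}q^{-\gamma(\log n)^2})$. This proves (13).

**Step 2: a missing colour is negligible.** We claim that, if $\mathcal C$ is not the set of all colours, then
$$T(\mathcal C,N_0)\ll q^{an}n^{b-2+\varepsilon}. \tag{14}$$

Split $\mathbf y$ into $\mathbf y''$, consisting of the large places with colour in $\mathcal C$, and the rest $\mathbf y'$. The part $\mathbf y'$ determines $\bar\rho=\mathbf y\bmod N_0$, and $h(\bar\rho)\ll n$. For $m\ge(\log n)^2$, the error in (11) is therefore $O(q^{-m/4})$.

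A Frobenius orbit of length $f$ in $W_{r,H}$ contributes $-\log(1-z^{rf})$ to $\sum_mb_{r,H}(m)z^{rm}/m$. There are $b$ such orbits over all dominant classes, and at most $b-1$ have colour in $\mathcal C$. So, uniformly in $\mathbf y'$, the generating series of $\mathbf y''$ is bounded coefficientwise by $(1-z)^{1-b}g_1(z)$. Here $g_1$ is a fixed series with non-negative coefficients and radius of convergence greater than $1$.

The part $\mathbf y'$ has $O(1)$ large places. Put $\Lambda=C(\log n)^2$. By (9) and (10), its generating series is bounded coefficientwise by
$$g_2(z)\,\exp\Big(C\sum_{l\le\Lambda}\frac{z^l}l\Big)\sum_{i\le C}\Big(C\log\frac1{1-z}\Big)^i,$$
with $g_2$ like $g_1$. The last factor is bounded coefficientwise by $O_\varepsilon(1)(1-z)^{-\varepsilon}$.

Hence $q^{-an}T(\mathcal C,N_0)\ll[z^n]\,(1-z)^{1-b-\varepsilon}g(z)$, where $g$ has non-negative coefficients and $g(1+1/\Lambda)\ll\Lambda^{O(1)}$. The terms of $g$ of degree at most $n/2$ contribute $O(n^{b-2+\varepsilon}\Lambda^{O(1)})$. The others contribute $O(n^{O(1)}(1+1/\Lambda)^{-n/2})$. This proves (14).

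Apply (14) with $N_0=N_{\mathcal C}$ and with $N_0=N$. Together with (13), it shows that our count equals
$$\sum_{\mathcal C}T(\mathcal C,N)=q^{an}\,|N|\,[z^n]\sum_{\bar\rho}E_{\bar\rho}(z) \tag{15}$$
up to an error $O(q^{an}n^{b-2+\varepsilon})$.

**Step 3: the Euler products.** Put $\Pi(z)=\prod(1-z^{rf})$, the product running over the $b$ orbits above. We show that $\sum_{\bar\rho}\Pi E_{\bar\rho}$ converges absolutely and uniformly to a holomorphic function on a disc $|z|\le\varrho_1$, with $\varrho_1>1$ close to $1$.

Let $A_v$ and $B_v$ be the contributions to the factor at $v$ of the dominant lifts and of the other ramified lifts. If $\bar\rho$ is ramified at $v$, then $A_v=0$ and the factor is $B_v$. Otherwise the factor is $1+A_v+B_v$.

On our disc, $A_v\ll q^{-2\deg v/3}$. So by (9), the product of $(1+A_v+B_v)e^{-A_v}$ over the unramified places is holomorphic and bounded uniformly in $\bar\rho$.

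By (10) and (11), $\Pi(z)\exp(\sum_vA_v)$ is the exponential of a series bounded by
$$C\sum_m\varrho_1^{Cm}\min\big(1,h(\bar\rho)q^{-m/2}\big)\ll h(\bar\rho)^{1/2}.$$
Choose lifts $y_v$ at the ramified places, of total size $n'$. By (H1), $h(\bar\rho)\ll1+n'$, so $\exp(O(h(\bar\rho)^{1/2}))\ll\varrho_1^{n'}$. By Lemma 3.1, these lifts determine $\bar\rho$ up to $O(1)$ choices. The required convergence now follows from (9), provided $\varrho_1^2\le\varrho$.

So the series in (15) is $1/\Pi(z)$ times a function holomorphic on a disc of radius greater than $1$. Its poles there are roots of unity, of order at most $b$. Partial fractions give the asymptotic formula, and the pole at $1$ gives the mean of $C$. Each limit in the statement is non-negative. It is positive when every $\bar\rho_v$ has a lift with $c<\infty$. ∎

**Proof of Theorem B.** The discriminant satisfies (H1), since it is the Artin conductor of a faithful representation. It satisfies (H2) by Lemma 2.1 and (3). If $\beta<a$, it satisfies (H3) by Theorem 2.2. For part (2), replace all values of $c$ above $B$ by $\infty$; then (H3) is trivial.

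A regular $G$-extension exists. Choose Artin–Schreier characters that are independent over $F\bar k$ to realize the Frattini quotient of $G$. Then lift to $G$, using freeness of $\Gamma_S$. So the mean of $C$ is positive, in part (2) as soon as $B$ is large. ∎

**Proof of Theorem A.** Both lower bounds follow from Theorem B(2), taking $B$ large.

For the upper bound, Lemma 2.1 and Theorem 2.2 give $n_r(Q)\ll_\varepsilon Q^{(a+\varepsilon)r-1}$ for all $r\ge1$ and all $Q$. Hence
$$\sum_{\mathbf y}q^{-(a+2\varepsilon)|\mathbf y|}\ll\prod_v\big(1+O(q^{-(1+\varepsilon)\deg v})\big)<\infty.$$
A $G$-extension is determined by its configuration, so $\mathcal N(X)\ll X^{a+2\varepsilon}$. ∎

**Proof of Corollary D.** By class field theory, applied to each Sylow subgroup, at most $C^{|S|+1}$ homomorphisms to $G'$ are unramified outside a given set $S$. A local homomorphism with $P$-part $y$ has discriminant exponent at least $|G'|\,c(y)$. If its $G'$-part is ramified, the exponent is at least $|G|(1-1/\ell)$. The preceding Euler product argument gives the upper bound.

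For the lower bound, fix one factor and vary the other. A $G'$-extension exists by Shafarevich's theorem [NSW, 9.6.1]. Varying the $P$-extension gives $\gg X^{a(P)/|G'|-\varepsilon}$, by Theorem A.

There are $\gg Y^{1/(\ell-1)}$ characters of order $\ell$ with discriminant at most $Y$ [Wr]. Twist the $G'$-extension by these, through a central subgroup of order $\ell$. All but finitely many twists are surjective, and the resulting $G$-extensions have discriminant $\ll Y^{|G|/\ell}$. This gives the other exponent. ∎

## 6. Proof of Theorem C

**(1) Abelian groups.** Write $G$ additively. Put $V^u=1+t^uO$ for integers $u\ge1$, and $V^0=V^1$. By local class field theory, $n_r(Q)$ counts the homomorphisms $\chi:V^1\to G$ with
$$r=|G|\sum_{u\ge0}\big(1-|\chi(V^u)|^{-1}\big).$$
The group $V^1$ has a topological $\mathbb Z_p$-basis consisting of the $1+\zeta t^i$, where $p\nmid i$ and $\zeta$ runs through an $\mathbb F_p$-basis of $\mathbb F_Q$. The subgroup $V^u$ is generated by their $p^e$-th powers with $ip^e\ge u$.

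Call a decreasing, eventually trivial filtration $(G^u)_{u\in\mathbb R_{\ge0}}$ *admissible* if $pG^u\subset G^{pu}$. For such a filtration, the number of $\chi$ with $\chi(V^u)\subset G^u$ for all integers $u\ge1$ is
$$Q^{\sum_{p\nmid i}\log_p|G^i|}. \tag{16}$$
Put
$$I=\Big(1-\frac1p\Big)\int_0^\infty\log_p|G^u|\,du,\qquad J=|G|\int_0^\infty\big(1-|G^u|^{-1}\big)\,du,$$
and let $\beta_0=\sup I/J$ over admissible filtrations with $J>0$.

Every $\chi$ defines the admissible filtration $\chi(V^{\lceil u\rceil})$, which has $J\le r$. Only $r^{O(1)}$ filtrations arise in this way, and the exponent in (16) is $I+O(1)$. Hence $\beta\le\beta_0$.

Fix a maximal chain $0=G_0\subset\dots\subset G_n=G$. Up to values at the jumps, a filtration drawn from this chain is given by numbers $f_1\ge\dots\ge f_n\ge0$, with $G^u\supset G_i$ exactly when $u<f_i$. Admissibility says that $f_j\ge pf_i$ whenever $pG_i\not\subset G_{j-1}$. These inequalities define a rational polyhedral cone, on which $I$ and $J$ are positive linear forms.

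So $\beta_0$ is attained by a filtration with all $f_i\in p\mathbb Z$. For that filtration, the exponent in (16) is exactly $I$, and every $\chi$ counted there has discriminant exponent at most $J$. Thus $\kappa_r\ge I$ for some $1\le r\le J$, and
$$a\ge(1+I)/J>\beta_0\ge\beta .$$
A filtration using one subgroup of order $p$ shows that $\beta_0\ge1/|G|$.

**(2) Wreath products.** Up to $O(1)$ choices, a homomorphism $y$ to $A\wr H$ is determined by its $H$-part $y_H$ and by homomorphisms $y_i:\mathrm{Gal}_{L_i}\to A$. Here the $L_i\cong K_{Q^{f_i}}$ are the factors of $L_{y_H}$. The tower formula gives
$$c(y)=|A|\,c(y_H)+\sum_if_i\,c(y_i).$$
Lemma 2.1 and Theorem 2.2, applied to $A$ and $H$, now give
$$\beta(A\wr H)\le\max\big(\beta(A),\ \beta(H)/|A|\big).$$
We have $\beta(H)\le1$ by (3). So part (1) shows that the right side is less than $a(A)$. Finally, $a(A\wr H)\ge a(A)$, by letting $A$ act on a single block.

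**(3) Log resolutions.** Let $\tilde Y$ be the resolution, and let $E_i$ be the components of the simple normal crossings divisor $\tilde Y\setminus Y$. Put $r_i=\operatorname{ord}_{E_i}\Delta>0$ and $A_i=1+\operatorname{ord}_{E_i}\omega$.

Points of $Y(K)$ with integral polynomial extend to arcs of $\tilde Y$. The resultant of $P$ and its derivative along a tangent vector is a regular function $\mathcal R$ on the tangent bundle of $\tilde Y$. It satisfies $R(x)=\operatorname{ord}\mathcal R(dx/dt)$.

Call $E_i$ *good* if $\mathcal R$ does not vanish identically over it. An arc in $Z_m(Q)$ has contact order at most $B$ with every component that is not good. If no component is good, then $\beta=-\infty$ by (3). Otherwise put $\lambda=\min A_i/r_i$ over the good components.

Arcs with contact orders $(e_i)$ have measure $O(Q^{-\sum A_ie_i})$. Hence $\mu(Z_m(Q))\ll m^dQ^{-\lambda m+O(1)}$, and (3) gives $\beta\le1-\lambda$.

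Take a good $E_i$ attaining the minimum. Take $Q$ large and such that the geometric components of $E_i$ are defined over $\mathbb F_Q$. The arcs that meet $E_i$ transversally, meet no other component, and have $R=0$ have measure $\gg Q^{-A_i}$. By (2) they have $c=r_i$. By (1), $\kappa_{r_i}\ge r_i-A_i$. Therefore
$$a\ge1-\lambda+1/r_i>\beta .\qquad∎$$

**Remark.** For abelian $G$, the formula of Theorem B(1) also holds for all $G$-extensions, with a different $C$. Split off the constant-field quotient of $\mathrm{Gal}_F^{\rm ab}$. The full count is then a non-negative linear combination of the regular counts for the subgroups $G_0\subset G$, with discriminant degrees multiplied by $[G:G_0]$. The local counts for $G_0$ are at most those for $G$, so no term has larger order of growth.
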